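\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}\def\E{{\mathbb E}}
\def\P{{\mathcal P}}\def\N{{\mathcal N}}\def\En{{\mathcal E}}\def\L{{\mathcal L}}

\begin{document}
\title[The exact order of a decoupling constant]{The exact order of the decoupling constant for quadratic Weyl sums in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $l^p$ decoupling constant of the surface $(s,t,s^2,t^2,st)$ up to constant factors, for every $p\ge2$. At the critical exponent $p=8$ the optimal loss is $(\log N)^{1/8}$, and the weak type inequality has no loss.
\end{abstract}
\maketitle

\section{Introduction}

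We study the surface $(s,t,s^2,t^2,st)$ in $\R^5$. With $e(z)=e^{2\pi iz}$, its extension operator over a square $S\subset[0,1]^2$ is
$$E_Sg(x)=\int_Sg(s,t)e(x_1s+x_2t+x_3s^2+x_4t^2+x_5st)\,dsdt.$$
Let $N=M^2$, where $M\ge2$ is a power of two, and let $\Delta$ run through the dyadic squares of side $1/M$. To a ball $B$ of radius $N$ and center $c_B$ we attach the weight $w_B(x)=(1+|x-c_B|/N)^{-100}$. The decoupling constant $D(N,p)$ is the least number such that
$$\|E_{[0,1]^2}g\|_{L^p(w_B)}\le D(N,p)\Big(\sum_\Delta\|E_\Delta g\|_{L^p(w_B)}^p\Big)^{1/p}$$
for all $g$ and $B$. Bourgain and Demeter \cite{BD} proved that
$$D(N,p)\lesssim_{\epsilon,p}N^\epsilon\max(N^{\frac12-\frac1p},N^{1-\frac5p}).$$
Our main theorem gives the true order of $D(N,p)$. Put
$$\L_p(M)=\sum_{0\le j\le\log_2M}2^{j(p-8)}.$$

\begin{theorem}\label{main}
For $2\le p<\infty$ we have
$$D(N,p)\sim N^{\frac12-\frac1p}\L_p(N^{1/2})^{1/p},$$
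with constants that depend only on an upper bound for $p$. In particular,
$$D(N,8)\sim N^{3/8}(\log N)^{1/8},$$
while $D(N,p)\sim_pN^{\frac12-\frac1p}$ for $p<8$ and $D(N,p)\sim_pN^{1-\frac5p}$ for $p>8$.
\end{theorem}

The logarithm disappears in weak $L^8$, and the exponent of summation can be lowered.

\begin{theorem}\label{main2}
Let $8/3<q\le8$ and $\Sigma=N^{\frac12-\frac1q}\big(\sum_\Delta\|E_\Delta g\|_{L^8(w_B)}^q\big)^{1/q}$. Then
$$\|E_{[0,1]^2}g\|_{L^{8,\infty}(w_B)}\lesssim_q\Sigma,\qquad \|E_{[0,1]^2}g\|_{L^8(w_B)}\lesssim_q(\log N)^{1/8}\,\Sigma.$$
Both inequalities are optimal up to the constant.
\end{theorem}

Bourgain, Demeter and Guo \cite{BDG} obtained the second inequality with $N^\epsilon$ in place of the logarithm, for $8/3\le q\le8$. Below $8/3$ the power of $N$ changes. We do not treat the endpoint $q=8/3$.

\medskip

Sharp powers of $N$ are now known for all Parsell--Vinogradov systems \cite{GZ} and all quadratic surfaces \cite{GOZZ}, always with an $N^\epsilon$ loss. The finer question has been studied mainly for the parabola. There Guth, Maldague and Wang \cite{GMW} reduced the loss to a power of $\log N$. The optimal power was found for periodic exponential sums in \cite{DFGGL} and \cite{LY}, and for decoupling by Du \cite{Du}, building on \cite{X1}. See \cite{X2}, \cite{X3} for hypersurfaces in higher dimensions. For our surface, which has codimension three, we know of no earlier reduction of the $N^\epsilon$ loss in decoupling.

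\medskip

The proof uses the inequality from \cite{BDG}, but only over ranges of scales short enough for its loss to be repaid. Suppose that the pieces $E_\Delta g$ are bounded by one, and consider the set where their sum has size $KM$. In the extremal example there is square root cancellation inside the squares of side $1/K$, and no cancellation between them. We decompose at this scale. The main task is to show that the part where these squares exceed square root size by a factor $h$ is smaller by a power of $h$, however large $K$ may be. Section \ref{long} replaces $K$ by a power of $h$. Section \ref{two} supplies the gain, by playing a bush argument against a high-low estimate. They are combined in Section \ref{rwt}. In Section \ref{sparse} we find further gains for sparse functions, which allow us to remove the boundedness assumption without loss.

Several ideas are borrowed. Pruning of wave packets and the high-low decomposition come from \cite{GMW}. Absorption of a weak type constant is used in \cite{DFGGL}. Du \cite{Du} also sums amplitude classes by means of an extra gain, though of a different kind. Section \ref{two} combines Bourgain's bushes \cite{B1} with Wolff's induction on scales \cite{W}, and Lemma \ref{weighted} is a version of the refined decoupling of \cite{GIOW}.

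\section{Number theoretical consequences}

Weyl sums over the integers with unit coefficients can also be studied by automorphic methods, see \cite{GMO} and the remark attributed to Wooley in the published version of \cite{BD}. In the next two statements the frequencies need not be integers.

\begin{corollary}\label{sums}
Let $\Xi\subset[0,1]^2$ have $O(1)$ points in each square of side $1/M$, and let
$$f(x)=\sum_{(s,t)\in\Xi}a_{s,t}\,e(x_1s+x_2t+x_3s^2+x_4t^2+x_5st).$$
If $B$ is a ball of radius at least $M^2$, $p\ge2$ and $\alpha>0$, then
$$\frac1{|B|}\int_B|f|^p\lesssim_pM^{p-2}\L_p(M)\|a\|_p^p,\qquad \frac{|B\cap\{|f|>\alpha\}|}{|B|}\lesssim\frac{M^6\|a\|_8^8}{\alpha^8}.$$
\end{corollary}
\begin{proof}
Cover $B$ by balls of radius $M^2$, and apply Theorems \ref{main} and \ref{main2} to functions approximating $\sum a_{s,t}\delta_{(s,t)}$.
\end{proof}

Let $P\ge2$, and let each of $S_X,S_Y$ consist of one real number from every interval $(i-1,i]$, $1\le i\le P$. Let $\tilde J_s$ count the $2s$-tuples of points $(X_i,Y_i)\in S_X\times S_Y$ for which
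$$\Big|\sum_{i\le s}\Phi(X_i,Y_i)-\sum_{i>s}\Phi(X_i,Y_i)\Big|$$
is at most $1/P$ for $\Phi=X,Y$, and at most $1$ for $\Phi=X^2,Y^2,XY$.

\begin{corollary}
Uniformly in $S_X,S_Y$, we have $\tilde J_4\lesssim P^8\log P$, and $\tilde J_s\lesssim_sP^{2s}+P^{4s-8}$ for $s\ne4$.
\end{corollary}
\begin{proof}
Take $\Xi=P^{-1}(S_X\times S_Y)$, $a=1$ and $M\sim P$. As in \cite{BD}, integrate $|f|^{2s}$ against a bump function at scale $M^2$ with nonnegative Fourier transform. This bounds $\tilde J_s$ by the average in Corollary \ref{sums}.
\end{proof}

All our upper bounds are attained by one example, the analogue of Bourgain's example for the parabola \cite{B2}. Fix a nonzero smooth $w:\R^2\to[0,1]$ supported in $(0,1)^2$, and let
$$f(x)=\sum_{n\in\Z^2}w(n/M)\,e(x_1n_1+x_2n_2+x_3n_1^2+x_4n_2^2+x_5n_1n_2).$$

\begin{proposition}\label{lower}
There is $c>0$ such that, for $1\le Q\le cM^2$,
$$|\{x\in[0,1]^5:|f(x)|\ge cM^2Q^{-1/2}\}|\gtrsim Q^4M^{-8}.$$
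Consequently $\int_{[0,1]^5}|f|^p\gtrsim M^p\L_p(M)$ for large $M$.
\end{proposition}
\begin{proof}
By averaging, $\gtrsim Q$ odd integers $m\in[Q,3Q]$ satisfy $\sum_{d|m}d^{-1}\lesssim1$, and hence $\varphi(m)\gtrsim m$. For such $m$ and $u$ modulo $m$, put $\ell=(1,u)$ and $\Lambda=\{n:m\mid n\cdot\ell\}$. A vector $n$ with $(n_2,m)=d$ lies in $\Lambda$ for at most $d$ values of $u$, and only if $d\mid n_1$. So $\Lambda$ has a nonzero vector shorter than $c_0\sqrt m$ for only $O(c_0^2m\sum_{d|m}d^{-1})$ values of $u$. Take $c_0$ small and discard these values. Now $\Lambda$ has a basis of length $O(\sqrt m)$, and its dual $\Lambda^*=\Z^2+\Z\ell/m$ is $\gtrsim m^{-1/2}$ separated. Choosing also $a$ coprime to $m$, we obtain $\gtrsim Q^3$ triples $(m,u,a)$.

Suppose that the quadratic part of the phase is $a(n\cdot\ell)^2/m+\beta(n)$, where $\beta$ has coefficients at most $c_1M^{-2}$. Put $w_\beta=w\,e(M^2\beta)$. Gauss sums and Poisson summation give
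$$f(x)=M^2\sum_{v\in\Lambda^*}\gamma_v\,\widehat{w_\beta}\big(M(v-(x_1,x_2))\big),\qquad|\gamma_v|=m^{-1/2}.$$
If $(x_1,x_2)$ is within $c_1/M$ of $\Lambda^*$, and $c_1,c$ are small, one term dominates and $|f|\gtrsim M^2Q^{-1/2}$. Each triple thus yields a set of measure $\gtrsim QM^{-8}$.

These sets are disjoint. Indeed, suppose that the forms $a(n\cdot\ell)^2/m$ of two triples differ by an integral form plus a form $\beta$ with coefficients $O(M^{-2})$. Then $\beta(n+n')-\beta(n)-\beta(n')$ is an integer on $\Lambda\times\Lambda'$. On the short bases it is $O(Q/M^2)$, hence zero. So $\beta=0$, and comparing coefficients shows that the triples agree. The last assertion follows by summing over $Q=4^{-j}M^2$.
\end{proof}

\section{Wave packets and two lemmas}

A linear change of variables turns the phase into
$$\Gamma(\xi)\cdot z=x\cdot\xi+\tfrac12\,\xi\cdot A\xi,\qquad z=(x,A),$$
where $\xi,x\in\R^2$ and $A$ is a symmetric $2\times2$ matrix. All scales below are powers of two. Let $\P_R$ be the partition of $[0,1]^2$ into squares of side $1/R$, and let $\E$ denote an average over squares. For $\tau\in\P_R$ with lower left corner $\xi_\tau$, put
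$$\pi_\tau z=x+A\xi_\tau,\qquad|z|_\tau=R^{-1}|\pi_\tau z|+R^{-2}\|A\|.$$
Then $R^{-2}|z|\lesssim|z|_\tau\lesssim R^{-1}|z|$, and $|z|_\theta\lesssim|z|_\tau$ if $\theta\subset\tau$. Let $\omega_\tau$ and $\omega_r$ be the probability densities proportional to $(1+|z|_\tau)^{-100}$ and $(1+|z|/r)^{-100}$. For a ball or cube $B$ of size $r$, let $\phi_B$ be a Schwartz function adapted to $B$, with $|\phi_B|\ge1$ on $B$ and spectrum in $B(0,1/r)$.

A \emph{family of level $R$} consists of functions $F_\tau\in L^2(\R^5)$, $\tau\in\P_R$, with spectra in the boxes
$$\{\zeta:\ |(\zeta-\Gamma(\xi_\tau))\cdot z|\le C_0|z|_\tau\text{ for all }z\}.$$
The constant $C_0$ is arbitrary, and implicit constants may depend on it. The family is \emph{normalized} if $\|F_\tau\|_\infty\le1$ for all $\tau$. For $r\le R$ and $\sigma\in\P_r$ we write
$$F_\sigma=\frac rR\sum_{\tau\subset\sigma}F_\tau,\qquad F=F_{[0,1]^2},$$
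$$\|F\|_{p,r}^p=\E_{\sigma\in\P_r}\|F_\sigma\|_p^p,\qquad G_r=G_r[F]=\E_{\sigma\in\P_r}|F_\sigma|^2.$$
The $F_\sigma$ form a family of level $r$, with $C_0$ increased by a bounded factor. We use the following standard facts.

\smallskip
\emph{Rescaling.} The map $z\mapsto(\pi_\sigma z/r,A/r^2)$ and a modulation turn $(F_\tau)_{\tau\subset\sigma}$ into a family of level $R/r$, with the same $C_0$ and with sum $F_\sigma$.

\smallskip
\emph{Orthogonality.} If $r_1\le r_2\le R$ and $r\ge r_2$, then
\begin{equation}\label{orth}
\|F\|_{2,r_1}\lesssim\|F\|_{2,r_2},\qquad G_{r_1}*\omega_r\lesssim G_{r_2}*\omega_r.
\end{equation}

\emph{Projections.} A smooth cutoff to the box of $\tau$ has a kernel $k_\tau$ with $F_\tau=F_\tau*k_\tau$ and $|k_\tau|\lesssim\omega_\tau$. For arbitrary $u_\tau\in L^2$, the functions $u_\tau*k_\tau$ form a family.

\smallskip
\emph{Wave packets.} The preimages of the unit lattice cubes under the rescaling map of $\tau\in\P_R$ are the \emph{plates} $T$ of direction $\tau$. They have volume $R^8$. Let $c_T$ be the center of $T$, and $w_T(z)=(1+|z-c_T|_\tau)^{-20}$. For each $\tau$, take a Schwartz partition of unity $\psi_T\ge0$ adapted to these plates, with spectra in the dual box. The \emph{amplitude} $b_T=\|\psi_T^{1/2}F_\tau\|_\infty$ satisfies $b_T^p\lesssim_nR^{-8}\int|F_\tau|^pw_T^n$ for every $n$. A set $\T$ of plates defines a family $F^\T_\tau=F_\tau\sum\psi_T$, the sum being over the $T\in\T$ of direction $\tau$. We have
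$$|F^\T_\tau|\le|F_\tau|,\qquad|F^\T_\tau|\lesssim_n\sum b_Tw_T^n,\qquad\|F^\T\|_{p,R}^p\lesssim R^6\sum_{T\in\T}b_T^p\lesssim\|F\|_{p,R}^p.$$

We quote two theorems. The first is the $l^{8/3}L^8$ decoupling, \cite[Theorem 5.2]{BDG} or \cite[Theorem 1.1]{GOZZ}. For families of level $R$ it reads
\begin{equation}\label{dec}
\|F\|_8\lesssim_\epsilon R^\epsilon\big(\E\|F_\tau\|_8^{8/3}\big)^{3/8}\le R^\epsilon\|F\|_{8,R}.
\end{equation}
The second is a case of the sharp restriction theorem for our surface \cite{BL}, \cite{O}:
\begin{equation}\label{res}
\|E_{[0,1]^2}g\|_{L^7(\R^5)}\lesssim\|g\|_{7/3}.
\end{equation}

\begin{lemma}\label{weighted}
Let $F$ have level $R$. Let $m_\tau$ be positive functions with $m_\tau(z)\le n\,m_\tau(z')(1+|z-z'|_\tau)^n$, and let $m=\E m_\tau$. Then
$$\int|F|^8m^{-2}\lesssim_{\epsilon,n}R^\epsilon\,\E\int|F_\tau|^8m_\tau^{-2}.$$
\end{lemma}
\begin{proof}
Take $r\sim R^{1/2}$, and put $m_\sigma=\E_{\tau\subset\sigma}m_\tau$ for $\sigma\in\P_r$. If $B$ has radius $R$, the $\phi_BF_\sigma$ form a family of level $r$. By \eqref{dec} and H\"older's inequality,
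$$m(c_B)^{-2}\int_B|F|^8\lesssim R^\epsilon\,\E\,m_\sigma(c_B)^{-2}\|\phi_BF_\sigma\|_8^8.$$
The $m_\sigma$ vary polynomially at scale $R$. Summing over $B$ therefore gives $\int|F|^8m^{-2}\lesssim R^\epsilon\E\int|F_\sigma|^8m_\sigma^{-2}$. Rescale and repeat. After $k$ steps the level is $R_k\sim R^{2^{-k}}$, and the trivial bound costs $R_k^{12}$.
\end{proof}

Suppose that $b_T\le\beta$ on $\T$, and that each point of a set $Y$ lies in at most $\kappa R^2$ of the dilates $R^\delta T$, $T\in\T$, where $\kappa\ge R^{-2}$. The lemma, with $m_\tau=R^{-2}+\sum w_T^{1/\delta}$, gives
\begin{equation}\label{poor}
\int_Y|F^\T|^8\lesssim_{\epsilon,\delta}R^\epsilon\kappa^2\beta^8R^6\,\#\T.
\end{equation}

\begin{lemma}\label{HL}
Let $F$ have level $R$, let $r\le R$ and $2\le p<\infty$. For $\sigma\in\P_r$ we can write $|F_\sigma|^2=u_\sigma+v_\sigma$, where $|u_\sigma|\lesssim\E_{\tau\subset\sigma}|F_\tau|^2*\omega_R$ and
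$$\|\E\,v_\sigma*\mu_\sigma\|_p^p\lesssim r^{-2}\max_{r\le\rho\le R}\|F\|_{2p,\rho}^{2p}$$
for all probability measures $\mu_\sigma$. In particular $G_r\lesssim G_R*\omega_R+|v|$, where $v=\E v_\sigma$ obeys this bound.
\end{lemma}
\begin{proof}
Let $\widehat{\varphi_\rho}$ be a smooth cutoff to $B(0,C/\rho)$, with $C$ so large that $|F_\sigma|^2*\varphi_r=|F_\sigma|^2$. Put $u_\sigma=|F_\sigma|^2*\varphi_R$. Only products $F_\tau\overline{F_{\tau'}}$ with $|\xi_\tau-\xi_{\tau'}|\lesssim1/R$ contribute to it, which gives the first bound. Similarly,
$$\E\,v_\sigma*\mu_\sigma=\sum_{r\le\rho<R}\rho^{-2}\sum_{\gamma,\gamma'}(F_\gamma\overline{F_{\gamma'}})*\mu_\sigma*(\varphi_\rho-\varphi_{2\rho}),$$
where $\gamma,\gamma'\in\P_\rho$ lie in a common $\sigma$ and are $O(1/\rho)$ apart. The spectrum of such a term lies in
$$\{\zeta:\ |\zeta|\sim1/\rho,\quad|\zeta\cdot z|\lesssim|z|_\gamma\text{ for all }z\}.$$
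These sets have bounded overlap. To see this, let $d=|\xi_{\gamma_1}-\xi_{\gamma_2}|>0$. Every $z$ is a sum of vectors in the kernels of $\pi_{\gamma_1}$ and $\pi_{\gamma_2}$ of length $O(|z|/d)$. A common point $\zeta$ therefore has $|\zeta|\lesssim d^{-1}\rho^{-2}$, so $d\lesssim1/\rho$.

Insert smooth multipliers adapted to these sets, and interpolate between Plancherel's theorem and the triangle inequality in $L^\infty$. As there are $O(\rho^2)$ terms, the contribution of $\rho$ has $L^p$ norm
$$\lesssim\rho^{-2}\rho^{2-4/p}\big(\rho^2\|F\|_{2p,\rho}^{2p}\big)^{1/p}=\rho^{-2/p}\|F\|_{2p,\rho}^2.$$
Now sum over $\rho$.
\end{proof}

\section{A two-ends estimate}\label{two}

For a family of level $R$ and $\alpha>0$, put
$$\N(F,\alpha)=\sum_{R\le r\le R^2}r^2\int\big(G_R*\omega_r-\alpha^2R^{-4}\big)_+^4.$$
When we apply the next result, this term will be controlled by Lemma \ref{HL}.

\begin{proposition}\label{ends}
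For every family of level $R$ and every real $S\in[1,R]$,
$$\alpha^8|\{|F|>\alpha\}|\lesssim_\epsilon R^\epsilon\Big[\Big(\frac SR\Big)^6\alpha^6\|F\|_{2,R}^2+S^{-\frac1{21}}\big(\|F\|_{8,R}^8+\N(F,\alpha)\big)\Big].$$
\end{proposition}
\begin{proof}
Put $\vartheta=199/200$. We prove by induction on $k$ that this holds for $S=R^{\vartheta^k}$, with $1/20$ in place of $1/21$. That is enough: for $S\ge R^\epsilon$ take the least $k$ with $R^{\vartheta^k}\le S$, and for $S<R^\epsilon$ use \eqref{dec}. The case $k=0$ is Chebyshev's inequality. Let $k\ge1$, fix a small $\delta>0$, and assume that $R$ is large. We write $\lessapprox$ for inequalities that lose $R^{O(\delta)}$.

The plates with $b_T\le c\alpha/R$ contribute at most $\alpha/4$ to $|F|$. The part $F'$ formed by those with $b_T>\alpha R$ satisfies
$$\alpha^8|\{|F'|>\alpha/4\}|\lesssim\alpha^6\|F'\|_2^2\lesssim R^{-6}\|F\|_{8,R}^8.$$
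Sort the other plates into sets $\T=\T(\beta,Q)$, according to the dyadic size $\beta$ of $b_T$ and the cube $Q$, from a grid of side $R^2$, that contains $c_T$. There are $O(\log R)$ values of $\beta$. The cubes with $z\notin R^\delta Q$ together contribute $O(R^{-10}\alpha)$ to $F(z)$. With $\alpha'=R^{-6\delta}\alpha$, it therefore suffices to estimate
$$\sum_\T\alpha^8\,|\{z\in R^\delta Q:|F^\T(z)|>2\alpha'\}|.$$

\emph{Dense sets.} Suppose that $\#\T\ge R^{11/4}$. On $Q$ we have
$$G_R*\omega_{R^2}\gtrsim\beta^2R^{-4}\#\T\gtrsim\alpha^2R^{-13/4}.$$
So $Q$ contributes $\gtrsim\beta^8R^{-2}(\#\T)^4\ge R^{1/4}\beta^8R^6\#\T$ to the term $r=R^2$ of $\N(F,\alpha)$. On the other hand, $\|F^\T\|_8^8\lessapprox\beta^8R^6\#\T$ by \eqref{dec}. The total from the dense sets is $\lessapprox R^{-1/4}\N(F,\alpha)$.

\emph{Sparse sets.} Suppose that $\#\T<R^{11/4}$. As long as some point $z_i=(x_i,A_i)$ lies in $R^\delta T$ for at least $R^{1.9}$ of the remaining plates, remove those plates and call them a bush with center $z_i$. At most $R^{0.85}$ bushes arise. Take $R'\sim R^\vartheta$, and cover $R^\delta Q$ by $\lessapprox R^{1/20}$ cubes $B$ of side $R'^2$. Let $\T_B$ be the union of the bushes centered within $R'^2$ of $B$. Each plate belongs to $O(1)$ of the sets $\T_B$.

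Let $z=(x,A)\in B$, and consider one of the other bushes. If $z,z_i\in R^\delta T$, then $|\pi_\tau(z-z_i)|\lesssim R^{1+\delta}$. This forces $\|A-A_i\|\gtrsim R'^2$, and confines $\xi_\tau$ to a strip of width $O(R^{1+\delta}/R'^2)$. Thus $z$ lies in $\lessapprox R^{1.01}$ dilated plates of this bush. Since $0.85+1.01<1.9$, the point $z$ lies in at most $2R^{1.9}$ dilated plates of $\T\setminus\T_B$. By \eqref{poor},
$$\sum_\T\sum_B\int_B|F^{\T\setminus\T_B}|^8\lessapprox R^{\frac1{20}-\frac15}\|F\|_{8,R}^8.$$

It remains to treat $B\cap\{|F^B|>\alpha'\}$, where $F^B=F^{\T_B}$. We apply the induction hypothesis to $\phi_BF^B$, viewed as a family of level $R'$, and sum over $\T$ and $B$. Only a part of volume $O(R^2R'^6)$ of each plate lies near $B$. Orthogonality and \eqref{dec} give
$$\sum\|\phi_BF^B\|_{2,R'}^2\lesssim(R'/R)^6\|F\|_{2,R}^2,\qquad\sum\|\phi_BF^B\|_{8,R'}^8\lessapprox\|F\|_{8,R}^8.$$
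For $R'\le r\le R'^2$, \eqref{orth} and Lemma \ref{HL} give
$$G_{R'}[\phi_BF^B]*\omega_r\lesssim G_R[F^B]*\omega_{\max(r,R)}+|v|*\omega_r,$$
where $v=0$ if $r\ge R$, and $\|v\|_4^4\lessapprox r^{-2}\|F^B\|_{8,R}^8$ otherwise. We have $\sum G_R[F^B]\lesssim G_R[F]$, and the function $u\mapsto(u-s)_+^4$ is superadditive. Also, the new threshold $\alpha'^2R'^{-4}$ exceeds $\alpha^2R^{-4}$ by a power of $R$. Hence
$$\sum\N(\phi_BF^B,\alpha')\lessapprox\N(F,\alpha)+\|F\|_{8,R}^8.$$
As $R'^{\vartheta^{k-1}}\sim R^{\vartheta^k}$, these three bounds close the induction.
\end{proof}

\section{Crossing a long range of scales}\label{long}

We now consider values close to the largest possible one. The losses in this section must not depend on the level. Write $a_\tau(y)=|F_\tau|*\omega_\tau(y)$. We use that $\sum_{z\in Z}|f(z)|^p\lesssim\|f\|_p^p$ if $Z$ is $\gtrsim1$ separated and $f$ has spectrum in a ball of radius $O(1)$.

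\begin{lemma}\label{count}
Let $F$ have level $R$, and let $Z$ be $\gtrsim1$ separated.

(i) If $Z\subset B(y,R)$, then $\sum_{z\in Z}|F(z)|^7\lesssim R^7\big(\E\,a_\tau(y)^{7/3}\big)^3$.

(ii) Let $F$ be normalized. If $Z$ lies in a translate of $\{|x|\lesssim R,\ \|A\|\lesssim1\}$, and $|F|\ge\nu R$ on $Z$, then $\#Z\lesssim\nu^{-2}$.
\end{lemma}
\begin{proof}
Let $B=B(y,R)$. The Fourier transform of $\phi_BF_\tau$ is $O(R^5a_\tau(y))$, and is supported within $O(1/R)$ of $\Gamma(\xi_\tau)$. Foliate the $O(1/R)$ neighborhood of the surface by its translates, and apply \eqref{res} to each. This gives $\|\phi_BF\|_7\lesssim R^{-3}R^4(\E a_\tau(y)^{7/3})^{3/7}$, and (i) follows. For (ii), take a cutoff $\phi$ adapted to the box. Orthogonality in $x$ gives $\|\phi F\|_2^2\lesssim\E\|\phi F_\tau\|_2^2\lesssim R^2$.
\end{proof}

\begin{proposition}\label{cross}
Let $H$ be a normalized family of level $K$, let $\lambda$ be large, and let $J\ge1$ be an integer. There is $L\le\min(K,\lambda^{71J})$ such that
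$$\Big(\frac K\lambda\Big)^7|\{|H|>K/\lambda\}|\lesssim_J\lambda^{7/J}\frac LK\Big(\E_{\sigma\in\P_{K/L}}\Big(\int_{|H_\sigma|>cL/\lambda}|H_\sigma|^7\Big)^{1/3}\Big)^3.$$
\end{proposition}
\begin{proof}
Take a power of two $\Lambda\in[\lambda^{70},2\lambda^{70})$. If $K\le\Lambda^J$, use $L=K$ and Chebyshev's inequality. Otherwise, let $Z$ be a maximal $1$-separated subset of $\{|H|>K/\lambda\}$. It is finite, and it suffices to bound $\#Z$.

\emph{Clusters.} Put $n_j(z)=\#(Z\cap B(z,K\Lambda^{-j}))$. Lemma \ref{count}(i) gives $n_0(z)\lesssim\lambda^7$. So for each $z\in Z$ there is $1\le j\le J$ with $n_{j-1}(z)\lesssim\lambda^{7/J}n_j(z)$. Fix a value of $j$ that serves at least $\#Z/J$ points, and put $L=\Lambda^j$, $R=K/L$. Let $Y$ be a maximal $\Lambda R$-separated set of these points, and let $Z_y=Z\cap B(y,R)$ for $y\in Y$. Then
\begin{equation}\label{clus}
\#Z\lesssim_J\lambda^{7/J}\sum_{y\in Y}\#Z_y,\qquad\#Z_y\lesssim\lambda^7.
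\end{equation}

\emph{Separating the clusters.} We construct sets $\Theta_y^r\subset\P_r$, for $r_0\le r\le R$, such that
\begin{equation}\label{sep}
|z-z'|_\sigma>1\quad\text{if }y\ne y',\ \sigma\in\Theta^r_y\cap\Theta^r_{y'},\ z\in Z_y,\ z'\in Z_{y'}.
\end{equation}
Here $r_0$ is the largest scale with $r_0\le R$ and $r_0^2\le c\Lambda R$. The separation of $Y$ allows us to take $\Theta_y^{r_0}=\P_{r_0}$. For $r>r_0$, put $\nu=\nu_r=(r/\Lambda R)^{1/5}\le\lambda^{-14}$. We pass from $\Theta^{r/2}_y$ to $\Theta_y^r$ in three steps, identifying sets of squares with their unions.

First, let $S_y$ consist of the $\sigma\in\P_r$ inside $\Theta_y^{r/2}$ for which some $z_{y,\sigma}\in Z_y$ has $|H_\sigma(z_{y,\sigma})|\ge\nu K/r$. For fixed $\sigma$, these points are $\gtrsim1$ separated in $|\cdot|_\sigma$, by \eqref{sep} at level $r/2$. Lemma \ref{count}(ii), applied to the rescaled $H_\sigma$, shows that for every $z$
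\begin{equation}\label{fat}
\begin{gathered}
\text{only $O(\nu^{-2})$ of the points $z_{y',\sigma}$ lie in}\\
z+\{(x,A):|\pi_\sigma(x,A)|\lesssim K,\ \|A\|\lesssim r^2\}.
\end{gathered}
\end{equation}

Second, let $S_y'$ be $S_y$ with all dyadic squares $I$ satisfying $|I\cap S_y|<\nu|I|$ removed. Then $|S_y\setminus S_y'|\le\nu$.

Third, call $\sigma$ \emph{blocked} for $y$ if $|z-z'|_\sigma\le1$ for some $z\in Z_y$ and $z'\in Z_{y'}$, with $y'\ne y$ and $\sigma\in S'_{y'}$. Let $\Theta_y^r$ be the set of unblocked squares of $S_y'$. Then \eqref{sep} holds.

We claim that the blocked squares have area $O(\nu)$. Fix a pair $z=(x,A)$, $z'=(x',A')$ that blocks some square, and put $\rho=\|A-A'\|$. Then $\Lambda R\lesssim\rho\le r^2$, and the squares blocked by this pair lie in a strip of width $O(r/\rho)$. Partition $[0,1]^2$ into dyadic squares $I$ of side $\sim\Lambda R/\rho$, no smaller than $1/r$. The strip fills a fraction $O(r/\Lambda R)=O(\nu^5)$ of each $I$. If $I$ contains a square blocked by the pair, then $|I\cap S_{y'}|\ge\nu|I|$. Moreover, every $\sigma\subset I$ then has $|\pi_\sigma(z-z')|\lesssim\Lambda R\le K$. Since $|z'-z_{y',\sigma}|\le2R\lesssim r^2$, the pair blocks an area
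$$\lesssim\nu^4\,\big|\{\sigma\in S_{y'}:z_{y',\sigma}\text{ lies in the set in \eqref{fat}}\}\big|.$$
Sum over $y'$ using \eqref{fat}, and over $z,z'$ using \eqref{clus}. The total is $O(\lambda^{14}\nu^2)=O(\nu)$, as claimed.

\emph{Conclusion.} Since $|H_\sigma|\le K/r$, each of the three steps changes $r^{-1}\sum_\sigma H_\sigma$ by $O(\nu_rK)$ on $Z_y$. Also $\sum_r\nu_r\lesssim\lambda^{-14}$. Let $\Theta_y$ be obtained from $\Theta_y^R$ by removing the squares with $a_\sigma(y)=|H_\sigma|*\omega_\sigma(y)\le2cL/\lambda$. As $|H_\sigma|\lesssim a_\sigma(y)$ on $Z_y$, for small $c$ we still have
$$\Big|R^{-1}\sum_{\sigma\in\Theta_y}H_\sigma\Big|\ge\frac K{2\lambda}\quad\text{on }Z_y.$$
Lemma \ref{count}(i) and Minkowski's inequality give
$$\Big(\frac K\lambda\Big)^7\sum_y\#Z_y\lesssim R^7\Big(\E_\sigma\Big(\sum_{y:\,\sigma\in\Theta_y}a_\sigma(y)^7\Big)^{1/3}\Big)^3.$$
The values $|H_\sigma|\le cL/\lambda$ account for at most half of each $a_\sigma(y)$. By \eqref{sep} and Jensen's inequality, the inner sum is $\lesssim R^{-8}\int_{|H_\sigma|>cL/\lambda}|H_\sigma|^7$. Now use \eqref{clus}.
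\end{proof}

\section{The weak type inequality for bounded families}\label{rwt}

In this section and the next, $F=(F_\theta)$ is a normalized family of level $M$. We put $\En=\|F\|_{2,M}^2$ and $\En_\tau=\E_{\theta\subset\tau}\|F_\theta\|_2^2$.

\begin{theorem}\label{bounded}
We have $\alpha^8|\{|F|>\alpha\}|\lesssim\En$ for all $\alpha>0$.
\end{theorem}

Fix $C_0$ and $M_0$. Let $W\ge1$ be the least constant that works for all levels $M\le M_0$. It is finite, as $|F|\le M$. No implicit constant below depends on $M_0$ or $W$. Rescaling and integrating over $\alpha$ gives
\begin{equation}\label{sub}
\|F\|_{p,r}^p\lesssim_pW\En\qquad(2\le p<8,\ r\le M).
\end{equation}

\begin{lemma}\label{short}
Let $h,n_0\ge2$ and $L\le\min(M,h^{n_0})$. Let $H$ be a family of level $L$ with $|H_\tau|\le|F_\tau|$ and $|H_\tau|\lesssim h$ for $\tau\in\P_L$. Then, for an absolute $c>0$,
$$\int\min(|H|,L)^8\lesssim_{n_0}h^{-c/\log n_0}\,W\En+h^4\|H\|_{2,L}^2.$$
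\end{lemma}
\begin{proof}
We may assume that $h$ is large. Here $\lessapprox$ allows a loss $h^\epsilon$, for arbitrary $\epsilon>0$. By \eqref{dec} and \eqref{sub},
\begin{equation}\label{eight}
\|H\|_{8,r}^8\lessapprox\|H\|_{8,L}^8\lesssim h^\epsilon\|F\|_{8-\epsilon,L}^{8-\epsilon}\lessapprox W\En\qquad(r\le L).
\end{equation}
Put $L_0=L$. While $L_i>h^{1/2}$, let $R_i$ be the least power of two with $R_i\ge L_i^{1/10}$, and put $L_{i+1}=L_i/R_i$. This stops after at most $n=\lceil10\log(2n_0)\rceil$ steps. Let
$$\lambda=h^{1/(20n)},\qquad\alpha_i=\lambda^iL_i,\qquad V_i=\E_{\sigma\in\P_{L/L_i}}\int\min(|H_\sigma|,\alpha_i)^8.$$
At the last index we have $\alpha_i\le h^{0.55}$, so $V_i\lesssim h^{3.3}\|H\|_{2,L}^2$. It therefore suffices to prove that
\begin{equation}\label{step}
V_i\lessapprox V_{i+1}+\lambda^{-1/42}W\En.
\end{equation}

Rescale each $\sigma\in\P_{L/L_i}$, so that $H$ has level $L_i$, and write $R=R_i$. Split $H=H'+H''$ into the plates of level $R$ with $b_T\le\alpha_{i+1}=\lambda\alpha_i/R$ and the rest. By \eqref{dec}, the contribution of $H'$ is $\lessapprox V_{i+1}$. By \eqref{eight},
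\begin{equation}\label{ltwo}
\|H''\|_{2,R}^2\lessapprox(\lambda\alpha_i/R)^{-6}W\En.
\end{equation}
So the values $|H''|\le\alpha_i/R^2$ contribute $\lessapprox R^{-6}W\En$, which is acceptable.

Let $\alpha_i/R^2\le\alpha\le\alpha_i$ and $R\le r\le R^2$. By \eqref{orth} and Lemma \ref{HL},
$$G_R[H'']*\omega_r\le G_R[H]*\omega_r\lesssim G_{L_i}[H]*\omega_{L_i}+|v|*\omega_r,$$
with $\|v\|_4^4\lessapprox r^{-2}W\En$. Next apply Lemma \ref{HL} to $F$, with $p=4-\epsilon$. Together with \eqref{sub}, it gives
$$G_{L_i}[H]\lesssim\min(h^2,G_{L_i}[F])\lesssim1+\min(h^2,|v'|),\qquad\|v'\|_p^p\lesssim L_i^{-2}W\En.$$
Thus $\|\min(h^2,|v'|)\|_4^4\lessapprox r^{-2}W\En$. The threshold $\alpha^2R^{-4}\ge L_i^2R^{-8}$ is large, and absorbs the bounded term. Hence $\N(H'',\alpha)\lessapprox W\En$. Proposition \ref{ends} with $S=\lambda^{1/2}$, together with \eqref{eight} and \eqref{ltwo}, now gives
$$\alpha^8|\{|H''|>\alpha\}|\lessapprox(\lambda^{-3}+\lambda^{-1/42})W\En.$$
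Sum over dyadic $\alpha$ and average over $\sigma$ to obtain \eqref{step}.
\end{proof}

For $K\le M$ and a large dyadic $h_0$, write $F=F^\flat+F^\sharp$. Here $F^\flat$ is formed by the plates of level $K$ with $b_T\le h_0$, and $F^\sharp$ by the other plates of that level.

\begin{proposition}\label{tall}
There is $c_1>0$ such that $K^8|\{|F^\sharp|>K/2\}|\lesssim h_0^{-c_1}W\En$.
\end{proposition}
\begin{proof}
For dyadic $h>h_0$, let $H$ be formed by the plates with $h/2<b_T\le h$. It is enough to show that, for some fixed $\epsilon>0$, the set $U=\{|H|>Kh^{-\epsilon}\}$ satisfies $K^8|U|\lesssim h^{-c_1}W\En$.

Apply Proposition \ref{cross} to $H/(Ch)$, with $\lambda=Ch^{1+\epsilon}\le h^2$. For some $L\le h^{142J}$, H\"older's inequality gives
\begin{align*}
K^8|U|&\lesssim h^{7\epsilon+14/J}\,L\;\E_{\sigma\in\P_{K/L}}\int_{|H_\sigma|>cLh^{-\epsilon}}|H_\sigma|^7\\
&\lesssim h^{8\epsilon+14/J}\Big(\E_\sigma\int\min(|H_\sigma|,L)^8\Big)^{1/8}\|H\|_{8,K/L}^7.
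\end{align*}
Apply Lemma \ref{short} and \eqref{eight} to each rescaled $H_\sigma$. By \eqref{sub} we have $\|H\|_{2,K}^2\lesssim h^{-5}\|F\|_{7,K}^7\lesssim h^{-5}W\En$. For $J\ge2$ we obtain
$$K^8|U|\lesssim_{J,\epsilon}h^{9\epsilon+14/J-c/\log J}\,W\En.$$
Choose $J$ large, and then $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
For $\alpha\le1$, use Chebyshev's inequality. For $1<\alpha\le M$, take $K\le\alpha<2K$. Apply Proposition \ref{cross} to $F^\flat/(Ch_0)$, with $J=1$ and $\lambda\sim h_0$. Since $|F^\flat_\sigma|\lesssim h_0L$, we get
$$K^8|\{|F^\flat|>K/2\}|\lesssim h_0^7L(h_0L)^5\|F^\flat\|_{2,K/L}^2\lesssim h_0^C\En.$$
With Proposition \ref{tall}, this shows that $W\le Ch_0^C+Ch_0^{-c_1}W$. Taking $h_0$ large gives $W\lesssim1$.
\end{proof}

From now on we use \eqref{sub} and Proposition \ref{tall} with $W\lesssim1$.

\section{Sparse families}\label{sparse}

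Let $d_\theta=\sum b_T^2w_T$, the sum being over the plates of direction $\theta\in\P_M$. Put $d_\tau=\E_{\theta\subset\tau}d_\theta$ and $d=d_{[0,1]^2}$. Note that $|F_\theta|^2\lesssim d_\theta\lesssim1$.

\begin{lemma}\label{thin}
For all $\alpha,\eta>0$ and $r\ge1$,
$$\alpha^8|\{|F|>\alpha,\ d\le\eta\}|\lesssim_\epsilon(r^\epsilon\eta^2+\alpha^8\eta^{-2}r^{-2})\En.$$
\end{lemma}
\begin{proof}
For $\sigma\in\P_{\min(r,M)}$ let $m_\sigma=|F_\sigma|^2*\omega_\sigma$, and let $m=\E m_\sigma$. Lemma \ref{weighted}, in which we ignore vanishing $F_\sigma$, and \eqref{sub} give
$$\int|F|^8m^{-2}\lesssim r^\epsilon\,\E\|F_\sigma\|_4^4\lesssim r^\epsilon\En.$$
If $r\ge M$, then $m\lesssim d$ and we are done. Otherwise apply Lemma \ref{HL} with $\mu_\sigma=\omega_\sigma$. Since $|F_\theta|^2*\omega_M*\omega_\sigma\lesssim d_\theta$ for $\theta\subset\sigma$, it gives $m\lesssim d+|v|$ with $\|v\|_2^2\lesssim r^{-2}\En$. Treat the sets $\{|v|\le\eta\}$ and $\{|v|>\eta\}$ separately.
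\end{proof}

We say that a family has \emph{density at most $\kappa$} if at most $\kappa M^2$ of the $F_\theta$ are nonzero. We always assume $M^{-2}\le\kappa\le1$.

\begin{proposition}\label{few}
If $F$ has density at most $\kappa$, then $\alpha^8|\{|F|>\alpha\}|\lesssim_\epsilon\kappa^{2-\epsilon}\En$.
\end{proposition}
\begin{proof}
We may assume that $\kappa$ is small. Take $h_0\sim\kappa^{-2/c_1}$. Let $\kappa_\tau$ be $\kappa$ plus the proportion of $\theta\subset\tau$ with $F_\theta\ne0$, so that $d_\tau\lesssim\kappa_\tau$. Apply Lemma \ref{thin} to the rescaled $F_\tau$, with $\eta\sim\kappa_\tau$ and with $r$ a large power of $1/\kappa$. Sum over dyadic heights in $[\kappa,Ch_0]$, and use the $L^2$ norm below $\kappa$. This gives
\begin{equation}\label{trunc}
\int\min(|F_\tau|,Ch_0)^8\lesssim\kappa^{-\epsilon}\kappa_\tau^2\En_\tau.
\end{equation}
The case $\tau=[0,1]^2$ settles $\alpha\le1$. For $1<\alpha\le M$, take $K\le\alpha<2K$. Proposition \ref{tall} disposes of $F^\sharp$. For $F^\flat$, we use Proposition \ref{cross} with $\lambda\sim h_0$ and $J$ large, then \eqref{dec}, and then \eqref{trunc}:
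\begin{align*}
K^8|\{|F^\flat|>K/2\}|&\lesssim\kappa^{-\epsilon}\big(\E_{\sigma\in\P_{K/L}}\|F^\flat_\sigma\|_8^{8/3}\big)^3
\lesssim\kappa^{-2\epsilon}\big(\E_{\tau\in\P_K}\|F^\flat_\tau\|_8^{8/3}\big)^3\\
&\lesssim\kappa^{-3\epsilon}\big(\E\,\kappa_\tau^{2/3}\En_\tau^{1/3}\big)^3\lesssim\kappa^{2-3\epsilon}\En.\qedhere
\end{align*}
\end{proof}

The second gain occurs when there are too few plates to fill a ball of radius $M^2$, unless $\alpha$ is close to its maximum.

\begin{proposition}\label{light}
Let $X=\min(M^{10}/\En,\,M/\alpha)$. Then $\alpha^8|\{|F|>\alpha\}|\lesssim X^{-c}\En$ for some $c>0$.
\end{proposition}
\begin{proof}
We may assume that $X$ is large. Put $\eta=X^{-1/10}$, and give each plate $T$ of level $M$ the mass $b_T^2$. The total mass is $O(\eta^{10}M^4)$. As long as some point $z_i=(x_i,A_i)$ lies in $\eta^{-1}T$ for remaining plates of total mass at least $\eta^2M^2$, remove these plates as a bush. There are $O(\eta^8M^2)$ bushes.

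Let $s(A)$ be the least singular value of $A$. For $T$ in the $i$th bush put
$$\chi_T(z)=\min\big(1,\ s(A-A_i)/(\eta^2M^2)\big),$$
and put $\chi_T=1$ if $T$ is in no bush. Define $d'_\tau$ and $d'$ like $d_\tau$ and $d$, with $w_T\chi_T^2$ in place of $w_T$. We claim that
\begin{equation}\label{cone}
\int(d-d')\lesssim\eta^2\En,\qquad\|d'\|_\infty\lesssim\eta^2.
\end{equation}
On each line parallel to the identity matrix, $\chi_T<1$ only on a set of length $O(\eta^2M^2)$. This gives the first bound. For the second, the plates with $z\notin\eta^{-1}T$, and those in no bush, contribute $O(\eta^2)$ to $d'(z)$. If $z,z_i\in\eta^{-1}T$, then $\xi_\theta$ lies in a disc of radius $O(\eta^{-1}M/s)$, where $s=s(A-A_i)$. So the $i$th bush contributes
$$\lesssim M^{-2}(1+\eta^{-1}M^2/s)^2\min(1,\eta^{-2}s/M^2)^2\lesssim M^{-2}\eta^{-6}.$$
Summing over the bushes proves \eqref{cone}.

For $0<\alpha_0\le1$ and $\tau\in\P_K$, let $Y_\tau=\{|F_\tau|>\alpha_0,\ d'_\tau\le\eta\}$. On this set either $d_\tau\le2\eta$ or $d_\tau-d'_\tau>\eta$. Lemma \ref{thin} with $r\sim\eta^{-2}$ and \eqref{cone} give
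\begin{equation}\label{Y}
\alpha_0^8\,\E|Y_\tau|\lesssim\eta\En.
\end{equation}
For $\alpha\le1$, take $K=1$ and $\alpha_0=\alpha$. Since $d'\le\eta$ everywhere, this finishes that case.

For $\alpha>1$, take $K\le\alpha<2K$ and $h_0\sim\eta^{-1/10}$, and let $\alpha_0$ be a small constant. Proposition \ref{tall} disposes of $F^\sharp$. Cut $F^\flat_\tau$ into its restrictions to the three sets
$$\{|F_\tau|\le\alpha_0\},\qquad\{|F_\tau|>\alpha_0,\ d_\tau'>\eta\},\qquad Y_\tau,$$
and convolve each with $k_\tau$. We obtain three families of level $K$. The sum of the first is at most $K/8$.

The function $\chi_T$ has Lipschitz constant $(K/\eta M)^2\le\eta$ with respect to $|\cdot|_\tau$. Hence $d'_\tau*\omega_\tau\lesssim d'_\tau+\eta^2$. The sum of the second family is therefore
$$\lesssim Kh_0\eta^{-1}\,\E\,d'_\tau*\omega_\tau\lesssim Kh_0\eta,$$
which is also at most $K/8$.

The third family $H$ has $|H_\tau|\lesssim h_0$, and $\|H\|_{2,K}^2\lesssim h_0^2\eta\En$ by \eqref{Y}. Theorem \ref{bounded} gives
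$$K^8|\{|H|>K/4\}|\lesssim h_0^8\eta\En\lesssim\eta^{1/5}\En.\qedhere$$
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{main2}}

We now drop the normalization.

\begin{proposition}\label{weak}
If $F$ has level $M$ and density at most $\kappa$, then
$$\alpha^8|\{|F|>\alpha\}|\lesssim_\epsilon\kappa^{2-\epsilon}\|F\|_{8,M}^8.$$
\end{proposition}
\begin{proof}
By passing to the families $\phi_QF$ and summing, it suffices to bound the part of the level set inside one cube $Q$ of side $M^2$. By homogeneity, assume that $\|F\|_{8,M}^8=M^{10}$.

Let $k_0\ge0$ be the largest integer with $2^{k_0}\le\max(1,c\alpha/M)$. Let $F^0$ be formed by the plates of level $M$ with $b_T\le2^{k_0}$. If $k_0>0$, then $|F^0|\le\alpha/2$. If $k_0=0$, Proposition \ref{few} applied to $\phi_QF^0$ gives
$$\alpha^8|Q\cap\{|F^0|>\alpha/2\}|\lesssim\kappa^{2-\epsilon}M^{10}.$$

For $k>k_0$, let $F^k$ be formed by the plates with $2^{k-1}<b_T\le2^k$. Then $F^k/(C2^k)$ is normalized, with $\En\lesssim2^{-8k}M^{10}$. For $\alpha_k\le\alpha$, consider this family at height $\alpha_k/(C2^k)$. The parameter in Proposition \ref{light} satisfies
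$$X\gtrsim\min(2^{8k},2^kM/\alpha)\gtrsim2^{k-k_0}.$$
A weighted geometric mean of Propositions \ref{few} and \ref{light} gives, for some $c_\epsilon>0$,
$$\alpha_k^8|\{|F^k|>\alpha_k\}|\lesssim\kappa^{2-\epsilon}2^{-c_\epsilon(k-k_0)}M^{10}.$$
Choose $\alpha_k$ proportional to $2^{-c_\epsilon(k-k_0)/16}$, with $\sum\alpha_k=\alpha/2$, and sum over $k$.
\end{proof}

Let $p\ge4$, and let $\alpha$ be dyadic. The plates with $b_T\le c\alpha/M$ contribute at most $\alpha/2$ to $|F|$. Estimate those with $b_T>\alpha/\kappa$ in $L^2$, and the others by Proposition \ref{weak}. Then
$$\alpha^p|\{|F|>\alpha\}|\lesssim M^6\Big(\alpha^{p-2}\sum_{b_T>\alpha/\kappa}b_T^2+\kappa^{2-\epsilon}\alpha^{p-8}\sum_{c\alpha/M<b_T\le\alpha/\kappa}b_T^8\Big).$$
Sum over $\alpha$, first with $\kappa=1$ and then with $p=8$. Since $\kappa\ge M^{-2}$, we obtain
\begin{equation}\label{strong}
\|F\|_p^p\lesssim\L_p(M)\|F\|_{p,M}^p,\qquad\|F\|_8^8\lesssim_\epsilon\kappa^{2-\epsilon}\log M\,\|F\|_{8,M}^8.
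\end{equation}
The first constant depends only on an upper bound for $p$. That inequality extends to $2\le p\le4$ by interpolating the map $(u_\theta)\mapsto M^{-1}\sum u_\theta*k_\theta$.

Next let $8/3<q\le8$, and suppose that $\E\|F_\theta\|_8^q=1$. Let $F_{(0)}$ consist of the $F_\theta$ with $\|F_\theta\|_8\le1$. For $j\ge1$, let $F_{(j)}$ consist of those with $2^{j-1}<\|F_\theta\|_8\le2^j$. Its density is $O(2^{-jq})$, so Proposition \ref{weak} gives
$$\|F_{(j)}\|_{8,\infty}\lesssim2^j2^{-jq(3-\epsilon)/8}.$$
For small $\epsilon$ this is summable, and $L^{8,\infty}$ is normable. The same argument applies to \eqref{strong}. Hence, for every family of level $M$,
\begin{equation}\label{lq}
\|F\|_{8,\infty}+(\log M)^{-1/8}\|F\|_8\lesssim_q\big(\E\|F_\theta\|_8^q\big)^{1/q}.
\end{equation}

If $B'$ is a ball of radius $N=M^2$, the functions $F_\Delta=\phi_{B'}E_\Delta g$ form a family of level $M$, with $MF=\phi_{B'}E_{[0,1]^2}g$. Apply \eqref{strong} and \eqref{lq} to it, and sum over a cover by balls $B'$ with the weights $w_B(c_{B'})$. For \eqref{lq} we also use Minkowski's inequality. Since $\sum_{B'}w_B(c_{B'})|\phi_{B'}|^p\lesssim w_B$, this proves the upper bounds in Theorems \ref{main} and \ref{main2}.

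For the lower bounds, let $g$ approximate $\sum_nw(n/M)\delta_{n/M}$, with one point in each $\Delta$ and with $w$ as in Proposition \ref{lower}. In the limit $|E_\Delta g|\le1$, and
$$E_{[0,1]^2}g(x)=f(x_1/M,\,x_2/M,\,x_3/N,\,x_4/N,\,x_5/N).$$
This function has period $N$ in each variable. For large $M$, Proposition \ref{lower} gives $D(N,p)^p\gtrsim M^{p-2}\L_p(M)$, and for bounded $M$ this is trivial. The same example shows that both inequalities in Theorem \ref{main2} are optimal. \qed

\end{document}
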